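\documentclass[12pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Free subgroups and semiprimitivity of group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any group containing a non-abelian free subgroup. We show that the Jacobson radical of $KG$ is zero for every field $K$ of characteristic zero. This settles, for all such groups, the semiprimitivity problem for the rational group algebra, which was left open by Amitsur in 1959. The primitivity criteria of \cite{AN} and \cite{Fl2} need, besides a free subgroup, a condition on every finite subset of $G$; no such condition is needed here. We apply the result to HNN extensions and amalgamated free products of arbitrary groups, and we show that a torsion-free counterexample to the semiprimitivity problem would have to be a non-amenable group without non-abelian free subgroups.
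\end{abstract}

\maketitle

\section{Introduction}
\label{int}

A ring $R$ is called semiprimitive when its Jacobson radical $J(R)$ is zero, that is, when each non-zero element of $R$ acts non-trivially on some irreducible $R$-module. In particular, primitive rings are semiprimitive. The semiprimitivity problem in characteristic zero asks whether $J(KG)=0$ for every group $G$ and every field $K$ of characteristic zero. It asks, in other words, for the analogue of Maschke's theorem for infinite groups. Our aim is to solve it for all groups which contain a non-abelian free subgroup.

The problem is one of the oldest in the theory of infinite group algebras. In 1950, Rickart \cite{Ri} used Banach algebras to prove that $\C G$ is always semiprimitive. In 1959, Amitsur \cite{Am59} obtained the same conclusion for every field of characteristic zero which is not algebraic over $\Q$, and reduced the remaining fields to $\Q$ itself. Whether $J(\Q G)=0$ for all $G$ has been open since then. The answer is known to be positive for locally finite, solvable, residually finite, linear and orderable groups, among others; see Passman \cite{Ps77}. Each of these results rests on a hypothesis about the whole group.

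Further cases come from the study of primitivity. In 1973, Formanek \cite{For} proved that the group algebras of non-trivial free products other than $\Z_2*\Z_2$ are primitive, and in 1989 Balogun \cite{Bal} treated certain amalgamated free products. Alexander and Nishinaka \cite{AN} unified these results. They proved that $KG$ is primitive for all fields $K$ under two hypotheses: $G$ has a non-abelian free subgroup of cardinality $|G|$, and $G$ satisfies a condition $(\ast)$, which says, roughly, that every finite subset of $G\setminus\{1\}$ has three conjugates satisfying no alternating relation. Their criterion was verified for non-elementary torsion-free hyperbolic groups by Solie \cite{So}, for countable acylindrically hyperbolic groups without non-trivial finite normal subgroups by Abbott and Dahmani \cite{AD}, and for countable groups with a topologically free, extremely proximal action by Flores \cite{Fl1}. Most recently, Flores \cite{Fl2} replaced $(\ast)$ by Ozawa's property PHP, keeping the free subgroup. Both $(\ast)$ and PHP are strong restrictions; for example, each fails as soon as $G$ has a non-trivial abelian normal subgroup.

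We will show that, for semiprimitivity in characteristic zero, the free subgroup is enough by itself:

\begin{theorem}\label{MAIN}
Let $G$ be a group which contains a non-abelian free subgroup. Then $\Q G$ is semiprimitive. Consequently, $KG$ is semiprimitive for every field $K$ of characteristic zero.
\end{theorem}

Nothing is assumed about the cardinality of $G$, its torsion, its normal subgroups, or the position of the free subgroup $F$ in $G$. The theorem is not a formal consequence of the semiprimitivity of $\Q F$, since a non-zero ideal of $\Q G$ need not meet $\Q F$. Its conclusion cannot be improved to primitivity, because $\Q[F\times\Z_2]$ is not prime. Nor can the hypothesis on $K$ be dropped, because $K[F\times\Z_p]$ has a non-zero nilpotent ideal in characteristic $p$.

A much simpler spectral argument, together with the work of Higson and Kasparov \cite{HK}, handles torsion-free amenable groups. We thus obtain the following:

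\begin{theorem}\label{TF}
Let $G$ be a torsion-free group and $K$ a field of characteristic zero. If $J(KG)\ne0$, then $G$ is non-amenable and has no non-abelian free subgroup.
\end{theorem}

We do not solve the problem for all groups. It remains open for amenable groups with torsion, and for non-amenable groups without non-abelian free subgroups.

To prove Theorem~\ref{MAIN}, we must find, in a given non-zero ideal of $\Q G$, an element $y$ such that $q-y$ is not a unit for some non-zero \emph{rational} number $q$. Any unitary representation in which $y=x^*x$ is non-zero supplies such a \emph{real} number $q$, namely the operator norm of $y$; the difficulty is that this norm may be transcendental. We therefore let the representation vary. In Section~\ref{SN} we construct a one-parameter family of operator seminorms on $\C G$ and show that the norm of $y$ depends continuously on the parameter. In Section~\ref{MF} we use the free subgroup to choose $y$ so that its norm is not constant, and hence passes through a rational value. Section~\ref{APP} contains applications, and Theorem~\ref{TF} is proved in Section~\ref{TFS}.

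The analytic ingredients have close precedents. The positive definite functions which we use are those of Haagerup \cite{Ha}. They were used to produce a continuum of $C^*$-norms for free groups by Okayasu \cite{Ok}, a result extended to groups with free subgroups by Wiersma \cite{Wi}, and Samei and Wiersma \cite{SW} proved continuity of such norms for a class of groups containing the free groups. Burger, Ozawa and Thom \cite{BOT} observed that the deformation of Pytlik and Szwarc \cite{PS} remains norm continuous after induction from a free subgroup. To our knowledge, the application of such deformations to the Jacobson radical is new.

Throughout, $\N$ is the set of positive integers. For $x=\sum_g x_gg\in\C G$ we put
$$
x^*:=\sum_g\overline{x_g}\,g^{-1},\qquad \norm{x}_1:=\sum_g|x_g|,\qquad \tau(x):=x_1,
$$
and we write $\Supp(x)$ for the support of $x$. Note that $\Q G$ is closed under $*$, and that $\tau(x^*x)=\sum_g|x_g|^2$. Functions on $G$ and unitary representations of $G$ are extended linearly to $\C G$, and $\lambda$ denotes the left regular representation on $\ell^2(G)$. For every unitary representation $\sigma$ we have $\norm{\sigma(x)}\le\norm{x}_1$.

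\section{Gauges and their seminorms}
\label{SN}

Here we attach a family of seminorms on $\C G$ to a function which we call a gauge, and we show that variation of these seminorms produces non-units. The group $G$ is arbitrary in this section.

A function $\varphi:G\to\C$ is positive definite if $\varphi(x^*x)\ge0$ for all $x\in\C G$. If also $\varphi(1)=1$, the Gelfand--Naimark--Segal construction gives a unitary representation $\sigma_\varphi$ of $G$ and a unit vector $\xi_\varphi$ such that $\varphi(x)=\ip{\sigma_\varphi(x)\xi_\varphi}{\xi_\varphi}$ and $\sigma_\varphi(\C G)\xi_\varphi$ is dense.

\begin{definition}\label{def:gauge}
Let $\psi:G\to[0,\infty]$ be a function with $\psi(1)=0$. For $z\in\C$, put
$$
\varphi_z(g):=\begin{cases}e^{-z\psi(g)}&\text{if }\psi(g)<\infty,\\ 0&\text{if }\psi(g)=\infty.\end{cases}
$$
We call $\psi$ a \emph{gauge} if $\varphi_t$ is positive definite for every real $t>0$.
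\end{definition}

\begin{definition}\label{def:norm}
Let $\psi$ be a gauge, and write $\sigma_r:=\sigma_{\varphi_r}$ for $r>0$. For $t>0$ and $x\in\C G$, put
$$
N_t(x):=\sup_{r\ge t}\norm{\sigma_r(x)}.
$$
\end{definition}

Thus $N_t(x)$ is the operator norm of $x$ in the unitary representation $\bigoplus_{r\ge t}\sigma_r$. It is a non-increasing function of $t$, bounded by $\norm{x}_1$. From now until the end of the section, we fix a gauge $\psi$ and an element $y=x^*x$ with $x\in\C G$.

\begin{theorem}\label{thm:cont}
If $0<s<t$, then
$$
0\le N_s(y)-N_t(y)\le\frac{2}{\pi}\arccos\Big(\frac st\Big)\,\norm{y}_1.
$$
In particular, $t\mapsto N_t(y)$ is continuous on $(0,\infty)$.
\end{theorem}

The proof uses two standard facts. The first is Hadamard's three lines theorem. The second recovers the norm of $y$ from its moments, as in the proof of \cite[Theorem~1]{CHH}.

\begin{lemma}\label{lem:three}
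Let $\Phi$ be an entire function which is bounded on the strip $0\le\re w\le\pi/2$. Suppose that $|\Phi|\le M_0$ on the line $\re w=0$ and $|\Phi|\le M_1$ on the line $\re w=\pi/2$. Then $|\Phi(\theta\pi/2)|\le M_0^{1-\theta}M_1^{\theta}$ for $0<\theta<1$.
\end{lemma}

\begin{lemma}\label{lem:mom}
Let $\varphi$ be a positive definite function with $\varphi(1)=1$.
\begin{enumerate}[(1)]
\item For all $f\in\C G$ and $n\in\N$, we have $0\le\varphi(f^*y^nf)\le\norm{f}_1^2\,\norm{\sigma_\varphi(y)}^n$.
\item Let $c\ge0$. Suppose that for each $f\in\C G$ there is a constant $C_f$ such that $\varphi(f^*y^nf)\le C_fc^n$ for all $n\in\N$. Then $\norm{\sigma_\varphi(y)}\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y:=\sigma_\varphi(y)$ and $\eta:=\sigma_\varphi(f)\xi_\varphi$. Then $Y$ is a positive operator, $\norm{\eta}\le\norm{f}_1$, and $\varphi(f^*y^nf)=\ip{Y^n\eta}{\eta}$. This gives (1).

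For (2), suppose that $\norm{\eta}=1$. Jensen's inequality for the spectral measure of $Y$ at $\eta$ gives
$$
\ip{Y\eta}{\eta}^n\le\ip{Y^n\eta}{\eta}\le C_fc^n.
$$
Taking $n$-th roots and letting $n\to\infty$, we get $\ip{Y\eta}{\eta}\le c$. Unit vectors of the form $\sigma_\varphi(f)\xi_\varphi$ are dense in the unit sphere, and $Y$ is positive, so $\norm{Y}\le c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Only the second inequality needs proof. Fix $r$ with $s\le r<t$, and define $\theta\in(0,1)$ by $r=t\sin(\theta\pi/2)$. For $f\in\C G$ and $n\in\N$, consider
$$
\Phi(w):=\varphi_{t\sin w}(f^*y^nf).
$$
Since $f^*y^nf$ has finite support, $\Phi$ is entire. Write $w=\alpha+i\beta$ with $0\le\alpha\le\pi/2$ and $\beta\in\R$. Then
$$
\re(t\sin w)=t\sin\alpha\cosh\beta\ge0,
$$
so $|\varphi_{t\sin w}(g)|\le1$ for all $g\in G$. Hence, on the whole strip,
\begin{equation}\label{eq:left}
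|\Phi(w)|\le\norm{f^*y^nf}_1\le\norm{f}_1^2\,\norm{y}_1^n.
\end{equation}
If $\alpha=\pi/2$, then $t\sin w=t\cosh\beta$ is a real number which is at least $t$. By Lemma~\ref{lem:mom}(1), we therefore have
\begin{equation}\label{eq:right}
|\Phi(w)|\le\norm{f}_1^2\,N_t(y)^n\qquad(\re w=\pi/2).
\end{equation}
It follows from (\ref{eq:left}), (\ref{eq:right}) and Lemma~\ref{lem:three} that
$$
\varphi_r(f^*y^nf)=\Phi(\theta\pi/2)\le\norm{f}_1^2\,\big(\norm{y}_1^{1-\theta}N_t(y)^\theta\big)^n.
$$
As $f$ and $n$ were arbitrary, Lemma~\ref{lem:mom}(2) and the inequality between the weighted geometric and arithmetic means give
$$
\norm{\sigma_r(y)}\le\norm{y}_1^{1-\theta}N_t(y)^\theta\le(1-\theta)\norm{y}_1+N_t(y).
$$
Now $1-\theta=\frac2\pi\arccos(r/t)\le\frac2\pi\arccos(s/t)$. Since also $\norm{\sigma_r(y)}\le N_t(y)$ for $r\ge t$, the assertion follows on taking the supremum over $r\ge s$.
\end{proof}

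Continuity has the following algebraic consequence, which is all that we will use later.

\begin{theorem}\label{thm:nonunit}
Let $0<s<t$, and let $q$ be a real number with $N_t(y)\le q\le N_s(y)$. Then $q-y$ is not a unit of $\C G$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:cont} and the intermediate value theorem, $q=N_{t_0}(y)$ for some $t_0\in[s,t]$. Let $\sigma:=\bigoplus_{r\ge t_0}\sigma_r$. Then $\sigma(y)$ is a positive operator of norm $q$, so $q$ lies in its spectrum, and $\sigma(q-y)$ has no bounded inverse. If $q-y$ had an inverse $z\in\C G$, then $\sigma(z)$ would be such an inverse.
\end{proof}

\section{Proof of Theorem~\ref{MAIN}}
\label{MF}

We need four lemmas. The first is Amitsur's reduction to the rational field, and the second collects two classical facts on free groups. The third builds a gauge from a free subgroup. The fourth, which is the main step, exhibits explicit non-units.

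\begin{lemma}[{\cite{Am57}, \cite{Am59}; see also \cite[Chapter~7]{Ps77}}]\label{lem:am}
Let $G$ be a group. If $J(\Q G)=0$, then $J(KG)=0$ for every field $K$ of characteristic zero.
\end{lemma}

\begin{lemma}\label{lem:free}
Let $H$ be the free group with basis $\{u,v\}$, and let $|h|$ denote the length of the reduced word representing $h\in H$.
\begin{enumerate}[(1)]
\item {\rm(Haagerup \cite[Lemma~1.2]{Ha})} For every $t>0$, the function $h\mapsto e^{-t|h|}$ is positive definite on $H$.
\item {\rm(Kesten \cite{Ke})} The element $\frac14(u+u^{-1}+v+v^{-1})$ has norm $\sqrt3/2$ in the regular representation of $H$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:gauge}
Let $H$ be a subgroup of $G$ which is free with basis $\{u,v\}$. Put $\psi(g):=|g|$ for $g\in H$, and $\psi(g):=\infty$ for $g\in G\setminus H$. Then $\psi$ is a gauge on $G$, and $N_1(y)\le\norm{\lambda(y)}$ whenever $y=x^*x$ with $x\in\C G$.
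\end{lemma}

\begin{proof}
Let $t>0$ and $f\in\C G$. Write $f=\sum_ig_if_i$, where $f_i\in\C H$ and the $g_i$ lie in distinct left cosets of $H$. If $i\ne j$, then the support of $f_i^*g_i^{-1}g_jf_j$ does not meet $H$. Hence
$$
\varphi_t(f^*f)=\sum_i\varphi_t(f_i^*f_i)\ge0
$$
by Lemma~\ref{lem:free}(1), and so $\psi$ is a gauge.

Now let $r\ge1$. Since $e^2>3$,
$$
\sum_{g\in G}\varphi_r(g)^2=1+\sum_{k\ge1}4\cdot3^{k-1}e^{-2rk}<\infty.
$$
Let $\delta\in\ell^2(G)$ be the characteristic function of the identity. By the Cauchy--Schwarz inequality, for all $f\in\C G$ and $n\in\N$,
$$
\varphi_r(f^*y^nf)\le\norm{\varphi_r}_2\,\norm{\lambda(f^*y^nf)\delta}_2\le\norm{\varphi_r}_2\,\norm{f}_1^2\,\norm{\lambda(y)}^n.
$$
Thus $\norm{\sigma_r(y)}\le\norm{\lambda(y)}$ by Lemma~\ref{lem:mom}(2). Taking the supremum over $r\ge1$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:key}
Let $a$ be a non-zero element of $\C G$, and put $b:=a^*a$. Let $H$ be a subgroup of $G$ which is free with basis $\{u,v\}$ and satisfies $H\cap\Supp(b)=\{1\}$, and put
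$$
P:=\tfrac14(u+u^{-1}+v+v^{-1}).
$$
If $m\in\N$ and $q\in\R$ satisfy
\begin{equation}\label{eq:q}
(3/4)^m\norm{b}_1\le q<\tau(b),
\end{equation}
then $q-P^mbP^m$ is not a unit of $\C G$.
\end{lemma}

\begin{proof}
Put $y:=P^mbP^m$. Since $P^*=P$, we have $y=x^*x$ with $x=aP^m$. Let $\psi$ be the gauge of Lemma~\ref{lem:gauge}. We estimate $N_t(y)$ from above at $t=1$, and from below for small $t$.

As a representation of $H$, the space $\ell^2(G)$ is a direct sum of copies of $\ell^2(H)$. So $\norm{\lambda(P)}=\sqrt3/2$ by Lemma~\ref{lem:free}(2). Lemma~\ref{lem:gauge} and (\ref{eq:q}) now give
\begin{equation}\label{eq:upper}
N_1(y)\le\norm{\lambda(y)}\le\norm{\lambda(P)}^{2m}\norm{b}_1=(3/4)^m\norm{b}_1\le q.
\end{equation}

The function $\varphi_0$ is the characteristic function of $H$, and so $\varphi_0(hgh')=\varphi_0(g)$ for all $h,h'\in H$ and $g\in G$. The element $P^m$ is supported in $H$, and its coefficients sum to $1$. Therefore
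$$
\varphi_0(y)=\varphi_0(b)=\tau(b)>q,
$$
where the second equality holds because $H\cap\Supp(b)=\{1\}$. As $y$ has finite support, $\varphi_s(y)\to\varphi_0(y)$ when $s\to0$. Hence there is $s\in(0,1)$ with $\varphi_s(y)>q$, and for this $s$,
\begin{equation}\label{eq:lower}
N_s(y)\ge\norm{\sigma_s(y)}\ge\varphi_s(y)>q.
\end{equation}
By (\ref{eq:upper}), (\ref{eq:lower}) and Theorem~\ref{thm:nonunit}, $q-y$ is not a unit of $\C G$.
\end{proof}

It remains to choose $H$, $m$ and $q$ for a given element of the radical.

\begin{proof}[Proof of Theorem~\ref{MAIN}]
Let $F$ be a subgroup of $G$ which is free with basis $\{c,d\}$. Assume that $J(\Q G)$ contains a non-zero element $a$. Then $b:=a^*a$ lies in $J(\Q G)$, and $\tau(b)=\sum_ga_g^2$ is a positive rational number.

Choose $k\in\N$ greater than the length, with respect to $\{c,d\}$, of every element of the finite set $F\cap\Supp(b)$. The elements $u:=c^k$ and $v:=d^k$ form a basis of a free subgroup $H$, and every non-identity element of $H$ has length at least $k$ with respect to $\{c,d\}$. Thus $H\cap\Supp(b)=\{1\}$.

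Put $q:=\tau(b)/2$, and choose $m$ so large that (\ref{eq:q}) holds. The element $P$ of Lemma~\ref{lem:key} lies in $\Q G$, and $q$ is a non-zero rational number, so
$$
q^{-1}P^mbP^m\in J(\Q G).
$$
Hence $1-q^{-1}P^mbP^m$ is a unit of $\Q G$, and therefore $q-P^mbP^m$ is a unit of $\C G$. This contradicts Lemma~\ref{lem:key}. We conclude that $J(\Q G)=0$, and the statement for other fields follows from Lemma~\ref{lem:am}.
\end{proof}

\section{HNN extensions and amalgamated free products}
\label{APP}

The primitivity theorems of \cite[Section~4]{AN} for non-ascending HNN extensions and for amalgamated free products assume that an associated or amalgamated subgroup meets one of its conjugates trivially. For semiprimitivity in characteristic zero, Theorem~\ref{MAIN} makes any such assumption unnecessary. It also makes it unnecessary to know that the group algebras of the base group or of the factors are semiprimitive. The existence of the free subgroups used below is well known; we recall the arguments, and refer to \cite[Chapter~IV]{LS} for the normal form theorems. In this section, $K$ is a field of characteristic zero.

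\begin{theorem}\label{HNN}
Let $A$ and $B$ be proper subgroups of a group $G$, let $\rho:A\to B$ be an isomorphism, and let $G^*=\langle G,t\mid t^{-1}at=\rho(a),\ a\in A\rangle$. Then $KG^*$ is semiprimitive.
\end{theorem}

\begin{proof}
No group is the union of two proper subgroups, so there is $g\in G\setminus(A\cup B)$. In a non-empty reduced word in $t$ and $gtg^{-1}$, consecutive non-zero powers of $t$ are separated by $g$ or $g^{-1}$, and neither of these lies in $A\cup B$. By Britton's lemma, such a word is not equal to $1$. Hence $t$ and $gtg^{-1}$ form a basis of a free subgroup, and Theorem~\ref{MAIN} applies.
\end{proof}

\begin{theorem}\label{AFP}
Let $G=A*_HB$, where $[A:H]\ge3$ and $[B:H]\ge2$. Then $KG$ is semiprimitive.
\end{theorem}

\begin{proof}
Choose $a_1,a_2\in A\setminus H$ with $a_2^{-1}a_1\notin H$, and $b\in B\setminus H$. Put $c:=a_1ba_2^{-1}$ and $d:=bcb^{-1}$. For $n\ne0$, the element $c^n$ has a normal form which begins and ends in $A\setminus H$, and so $d^n=bc^nb^{-1}$ has one which begins and ends in $B\setminus H$. An alternating product of such powers is again in normal form, and is therefore not equal to $1$. Hence $c$ and $d$ form a basis of a free subgroup, and Theorem~\ref{MAIN} applies.
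\end{proof}

Unlike $(\ast)$ and PHP, the hypothesis of Theorem~\ref{MAIN} passes to overgroups and to arbitrary extensions. The next statement is the result.

\begin{corollary}\label{SUBQ}
Suppose that some subgroup of a group $G$ maps onto one of the following:
\begin{enumerate}[(1)]
\item a group $G^*$ as in Theorem~\ref{HNN}, or a group $A*_HB$ as in Theorem~\ref{AFP};
\item a finitely generated linear group, over any field, which is not virtually solvable;
\item a group with a finite presentation having at least two more generators than relators.
\end{enumerate}
Then $KG$ is semiprimitive.
\end{corollary}

\begin{proof}
Each of the listed groups has a free subgroup of rank two: see the two proofs above for (1), Tits \cite{Ti} for (2), and Baumslag and Pride \cite{BP} for (3). Preimages of its two basis elements form a basis of a free subgroup of $G$. Now apply Theorem~\ref{MAIN}.
\end{proof}

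\section{Semiprimitivity of group algebras of torsion-free groups}
\label{TFS}

If $a\in J(\Q G)$, then $q-a^*a$ is a unit for every non-zero $q\in\Q$, so the spectrum of $a^*a$ in any unitary representation contains no interval. So far we have contradicted this by varying the representation. For many torsion-free groups the regular representation is enough. The two observations which follow are short and may be known to specialists, although we have no reference for them. We write $C_r^*(G)$ for the norm closure of $\lambda(\C G)$. The trace $\tau$ extends to a faithful positive trace on it.

\begin{proposition}\label{prop:tf}
Let $G$ be a group which satisfies one of the following conditions:
\begin{enumerate}[(1)]
\item for each finitely generated subgroup $H$ of $G$, the only projections in $C_r^*(H)$ are $0$ and $1$;
\item the classes of the trivial units $qg$, where $q\in\Q\setminus\{0\}$ and $g\in G$, generate a subgroup of $K_1(\Q G)$ with torsion quotient.
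\end{enumerate}
Then $J(\Q G)=0$.
\end{proposition}

\begin{proof}
Let $a\in J(\Q G)$, and put $y:=a^*a\in J(\Q G)$. Since $\tau(y)=\sum_ga_g^2$, it suffices to show that $y=0$.

(1): Let $H$ be the subgroup generated by $\Supp(a)$. As $\ell^2(G)$ is a direct sum of copies of $\ell^2(H)$, the spectrum $\Sigma$ of $\lambda(y)$ equals the spectrum of $y$ in $C_r^*(H)$. If $\Sigma$ were disconnected, the continuous functional calculus would give a projection in $C_r^*(H)$ other than $0$ and $1$. So $\Sigma$ is a connected subset of $\R$. It contains no non-zero rational number, and is therefore a single point $\mu$. As $\lambda(y)$ is self-adjoint, $y=\mu\cdot1$. Then $\mu=\tau(y)$ is rational, and hence $\mu=0$.

(2): Let $\varepsilon:\Q G\to\Q$ be the augmentation map. For $w\in\GL_n(\Q G)$, put
$$
D(w):=\exp\big(\tau_n(\log|\lambda(w)|)\big),\qquad D'(w):=|\det\varepsilon(w)|,
$$
where $\tau_n$ is the sum of the values of $\tau$ on the diagonal entries. The function $D$ is the determinant of Fuglede and Kadison, and it is multiplicative by \cite{FK}. Both $D$ and $D'$ are unchanged by stabilization, so they define homomorphisms from $K_1(\Q G)$ to the torsion-free group $\R_{>0}$. They agree on trivial units, and so $D=D'$.

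Since $\ker\varepsilon$ is a maximal ideal, $\varepsilon(y)=0$. For the unit $1+y$ we obtain
$$
\tau\big(\log(1+\lambda(y))\big)=\log D(1+y)=\log D'(1+y)=0.
$$
The operator $\log(1+\lambda(y))$ is positive and $\tau$ is faithful, so $y=0$.
\end{proof}

Condition (2) is a stable form of the classical hypothesis that $\Q G$ has only trivial units. Condition (1) is the Kadison--Kaplansky property. According to a recent preprint \cite{OAI}, it does not hold for all torsion-free groups. For amenable groups, however, it follows from the Baum--Connes conjecture, proved for them by Higson and Kasparov:

\begin{lemma}[{\cite{HK}; see \cite{Va}}]\label{lem:hk}
If $H$ is a countable torsion-free amenable group, then the only projections in $C_r^*(H)$ are $0$ and $1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{TF}]
Let $G$ be torsion-free with $J(KG)\ne0$. Then $J(\Q G)\ne0$ by Lemma~\ref{lem:am}, and $G$ has no non-abelian free subgroup by Theorem~\ref{MAIN}. If $G$ were amenable, then Lemma~\ref{lem:hk} would apply to each of its finitely generated subgroups, and Proposition~\ref{prop:tf}(1) would give $J(\Q G)=0$. Hence $G$ is non-amenable.
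\end{proof}

\begin{remark}
Torsion-free non-amenable groups without non-abelian free subgroups exist, by Ol'shanskii \cite{Ol}, so Theorem~\ref{TF} does not dispose of all torsion-free groups. By Proposition~\ref{prop:tf}, a counterexample among them would also have to violate both (1) and (2).
\end{remark}

\end{document}
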